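\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\js}{\langle s\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}

\title{Non-Uniqueness of Complete Solutions for the Ricci Flow with Bounded Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $n\ge8$ we construct two different complete Ricci flows which are smooth up to the initial time, start from the same metric and have uniformly bounded Ricci curvature. Hence the curvature bound in the uniqueness theorem of Chen and Zhu cannot be replaced by a Ricci bound. For any prescribed $\delta>0$ the curvature of our examples can be made to grow at most like the power $2+\delta$ of the distance, so the exponent in Kotschwar's uniqueness theorem for quadratic growth is optimal.
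\end{abstract}

\section{Introduction}
We study the initial value problem for Hamilton's Ricci flow $\partial_tg=-2\Ric(g)$ on a complete, non-compact manifold. For an initial metric of bounded curvature Shi \cite{Shi89} constructed a solution of bounded curvature, and Chen and Zhu \cite{CZ06} proved that there is only one such solution. On surfaces completeness alone implies uniqueness, by work of Topping \cite{Top15}.

Since the Ricci tensor is the velocity of the flow, it is natural to ask whether a bound on this tensor is enough for uniqueness. Up to dimension three the Ricci tensor controls the full curvature. In higher dimensions several results point towards a positive answer. Kotschwar \cite{Kot17} showed that a complete flow with bounded Ricci curvature keeps bounded curvature for a short time if it has bounded curvature initially; see also \cite{KMW16}. In \cite{Kot14} he proved uniqueness among uniformly equivalent flows whose curvature grows at most quadratically, under a volume condition which follows from a Ricci bound. Lee \cite{Lee25} proved uniqueness among complete flows with $|\Rm|\le C/t$. Recently Huang and Peng \cite{HP26} obtained short-time uniqueness among all complete flows, provided that the initial metric has Ricci curvature bounded below and positive injectivity radius. Non-uniqueness is known to occur for singular initial data, see Angenent and Knopf \cite{AK22}, and when the initial metric is attained in a weakened sense, see Topping \cite{Top12}.

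We will show that the answer is negative in all dimensions $n\ge8$; see Theorem~\ref{main}. The same examples show that the exponent two in \cite{Kot14} cannot be increased, that the assumption on the injectivity radius in \cite{HP26} cannot be dropped, and that a complete flow with bounded Ricci curvature may lose an isometry of its initial metric.

As in Tychonoff's example \cite{Tyc35} for the heat equation, a signal enters from spatial infinity. Here, however, the signal has to be so small that it hardly changes the Ricci tensor. We therefore pass it through a chain of amplifiers. These consist of small copies of a Ricci-flat black hole metric with horizon $S^2\times S^2$, which Gibbons and Hartnoll \cite{GH02} found to be unstable under changing the ratio of the two spheres. As in the Gregory--Laflamme instability \cite{GL93}, a perturbation which oscillates along an additional circle grows only if this circle is long enough. Letting the circle shrink, we can switch each amplifier off before the signal becomes large. The black hole also has a symmetric instability of the type found by Gross, Perry and Yaffe \cite{GPY82}, whose effect on the Ricci flow was studied in \cite{HW06}. This one cannot be switched off. We suppress it by the choice of the initial metric, using a Carleman estimate and duality in the manner of H\"ormander \cite{Hor63}.

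We begin with a reference solution which contains the amplifiers. We then state the theorem and reduce it to a system for a symmetric tensor and a scalar function. This system is solved in Section~\ref{proof} by a fixed point argument, based on three linear estimates which we prove in Section~\ref{linear}. The appendix contains the spectral bounds for the black hole and the construction of the reference solution.

\section{A Reference Solution for the Ricci Flow in Eight Dimensions}\label{reference}
Let $\gamma_1,\gamma_2$ be the unit round metrics on the factors of $S^2\times S^2$. On $F=\R^2\times S^2\times S^2$ we use the generalised Schwarzschild metric
\[
g_F=U\,d\theta^2+\frac{dr^2}{U}+\frac{r^2}{3}(\gamma_1+\gamma_2),\qquad U=1-r^{-3},\quad r\ge1,\quad \theta\in\R/\tfrac{4\pi}3\mathbb Z .
\]
It is smooth, complete and Ricci-flat, it has bounded geometry, and its curvature tends to zero at infinity. The function $r$ is smooth on $F$. The group $\Gamma_F=O(2)\times\operatorname{Isom}(S^2\times S^2)$ acts isometrically and contains the involution $\iota$ which exchanges the spheres.

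We write $(\mathring Rh)_{ij}=R_{ikjl}h^{kl}$ and $\Delta_Lh=\Delta h+2\mathring Rh-\Ric\circ h-h\circ\Ric$. The following lemma is proved in Appendix~\ref{spectral}.

\begin{lemma}\label{fibre}
\textup{(i)} There are $\kappa>7/10$ and a positive function $\Phi=\Phi(r)$ with
\[
\Delta_F\Phi+6r^{-2}\Phi=\kappa\Phi,\qquad \e^{-Cr}\le\Phi\le C\e^{-r/C},\qquad|\nabla^i\Phi|\le C_i\Phi .
\]
\textup{(ii)} On $\Gamma_F$-invariant symmetric two-tensors in $L^2(F)$ the spectrum of $\Delta_F+2\mathring R_F$ lies in $(-\infty,14/5]$. The spectral subspace of $(0,\infty)$ has an orthonormal basis of eigentensors $e_i$, with eigenvalues $\mu_i$, which are trace-free and divergence-free.
\end{lemma}

The point of these numbers is that $14/5<4\kappa$.

Let $M=\R\times S^1\times F$, with coordinates $s\in\R$ and $x\in\R/2\pi\mathbb Z$ on the first two factors, and let $\js=(1+s^2)^{1/2}$. For functions $a,f,\omega$ of $(s,t)$ we set
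\begin{equation}\label{G}
G=\e^{2a}ds^2+\phi^2\bigl(\kappa^{-1}\e^{-2\omega}dx^2+g_F\bigr),\qquad\phi=\e^f,
\end{equation}
and
\[
\partial=\e^{-a}\partial_s,\qquad Z=-(7\partial f-\partial\omega)\,\partial .
\]
Since $F$ is Ricci-flat, the formulas for warped products show that the equation $\partial_tG=-2\Ric(G)+\mathcal L_ZG$ is equivalent to
\begin{equation}\label{system}
f_t=\partial^2f,\qquad\omega_t=\partial^2\omega,\qquad a_t=6(\partial f)^2+(\partial f-\partial\omega)^2 .
\end{equation}

Fix $\sigma\in(0,1/5]$ and put
\[
s_k=100^{10k/\sigma},\qquad\varepsilon_k=100^{-k}=s_k^{-\sigma/10},\qquad k\ge1 .
\]
From now on all constants may depend on $\sigma$. Choose smooth functions $0\le\chi_1,\chi_2\le1$ such that $\chi_1=1$ on $[\frac34,\frac54]$, $\chi_2=1$ on $[\frac12,\frac32]$, and with supports in $[\frac12,\frac32]$ and $[\frac14,\frac74]$ respectively. Choose a smooth function $B$ with $B(y)=y^2$ for $|y|\le1$ and $B(y)\ge1$ for $|y|\ge1$, constant for $|y|\ge2$. Our initial data are $a_0=0$ and
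\begin{align*}
f_0&=-\Bigl(1+\frac{3\sigma}2\Bigr)\sum_k\chi_1(s/s_k)\log s_k,\\
\omega_0&=\sum_ks_k^{-2\sigma}\chi_2(s/s_k)\bigl(B(s-s_k)-\varepsilon_k\bigr).
\end{align*}
Let $J=\bigcup_k[s_k/4,7s_k/4]$ and $\rho(s)=\js^{-2\sigma}\e^{-\operatorname{dist}(s,J)}$.

\begin{lemma}\label{background}
There are $T_0\in(0,1)$ and smooth functions $a,f,\omega$ on $\R\times[-T_0,T_0]$ which take these values at $t=0$, solve \eqref{system} for $t\ge0$ and satisfy
\[
\omega=O(\rho),\qquad f-f_0=O(\rho^2),\qquad a=O(\rho^2).
\]
The same bounds hold for each of their partial derivatives.
\end{lemma}

This is proved in Appendix~\ref{existence}. We call the corresponding family \eqref{G} the \emph{reference solution}; its extension to $t<0$ is only auxiliary. The metrics $G(t)$ are complete, $Z$ and $\Ric(G)$ are bounded, and
\begin{equation}\label{phi}
C^{-1}\le\phi^{-2}\le C\js^{2+3\sigma},\qquad|\Rm(G)|\le C\js^{2+3\sigma}.
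\end{equation}
Outside the support of $f_0$ the function $\phi^{-2}$ is bounded. The growth rate of the signal will be
\[
\cV=\kappa\phi^{-2}(1-\e^{2\omega}).
\]

\begin{lemma}\label{potential}
After decreasing $T_0$, the following holds for $0\le t\le T_0$.

\textup{(i)} $|\cV|\le C\js^{2+\sigma}$.

\textup{(ii)} $\cV\le C$ outside the sets $\{|s-s_k|\le1,\ t\le\varepsilon_k\}$.

\textup{(iii)} $\cV\ge c\,s_k^{2+\sigma}\varepsilon_k$ for $|s-s_k|\le\frac12\sqrt{\varepsilon_k}$ and $t\le\varepsilon_k/6$, where $c>0$.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{phi} and $\omega=O(\rho)$. On the support of $\chi_1(\cdot/s_k)$ we have $|\omega_t|+|\omega_{tt}|\le Cs_k^{-2\sigma}$. Where $|s-s_k|\ge1$ on this support, $\omega_0\ge\frac12s_k^{-2\sigma}$, so $\omega\ge0$ if $T_0$ is small. Where $|s-s_k|\le1$, we have $\omega_t(s,0)=2s_k^{-2\sigma}$. For small $T_0$ this gives
\[
(s-s_k)^2-\varepsilon_k+t\le s_k^{2\sigma}\omega\le(s-s_k)^2-\varepsilon_k+3t .
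\]
The lower bound yields (ii). In the region of (iii) the upper bound is at most $-\varepsilon_k/4$, while $\phi^{-2}\ge c\,s_k^{2+3\sigma}$.
\end{proof}

\section{Symmetry Breaking Solutions for the Ricci Flow}
Let $\Gamma$ be the group generated by $\Gamma_F$ and the maps $x\mapsto-x$ and $x\mapsto x+\pi$. It acts by isometries of $G$.

\begin{definition}
A symmetric two-tensor on $M$ is \emph{even} if it is $\Gamma$-invariant. A function $u$ on $M$ is \emph{odd} if it is $\Gamma_F$-invariant and changes sign under both $x\mapsto-x$ and $x\mapsto x+\pi$.
\end{definition}

If $h$ is even and small, then by invariance
\[
\bar g:=G+h=\hat g+b^2(\gamma_1+\gamma_2),
\]
where $\hat g$ is a metric and $b$ a positive function on the base $\R\times S^1\times\R^2$. For odd $u$ we put
\begin{equation}\label{ansatz}
g_u=\hat g+b^2\bigl(\e^{2u}\gamma_1+\e^{-2u}\gamma_2\bigr),
\end{equation}
so that $\iota^*g_u=g_{-u}$. We look for a solution of this form in which $u$ vanishes at $t=0$ but not afterwards. This leads to the following theorem.

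\begin{theorem}\label{main}
Let $n\ge8$ and $\delta>0$. There are a complete Riemannian manifold $(M^n,g_0)$, a time $T>0$ and two complete Ricci flows $g^+(t)$ and $g^-(t)$, smooth on $M^n\times[0,T]$, such that
\[
g^+(0)=g^-(0)=g_0,\qquad g^+(t)\ne g^-(t)\quad\text{for all }t\in(0,T],
\]
and, for some constant $C$ and some point $p_0$,
\[
|\Ric(g^\pm)|\le C,\qquad|\Rm(g^\pm)|\le C\bigl(1+d_{g_0}(p_0,\cdot)\bigr)^{2+\delta}\quad\text{on }M^n\times[0,T].
\]
The two flows are exchanged by an isometric involution of $g_0$.
\end{theorem}

\begin{remark}
The Ricci bound makes $g^\pm(t)$ uniformly equivalent to $g_0$ and gives at most exponential volume growth. Thus all assumptions of \cite[Theorem 2]{Kot14} hold, except that the exponent $2$ is replaced by $2+\delta$. We do not know whether such examples exist in dimensions four to seven.
\end{remark}

We use the gauge of DeTurck \cite{DeT83}. The vector field $W=\operatorname{tr}_{\bar g}(\nabla^{\bar g}-\nabla^G)$ is $\Gamma$-invariant, hence tangent to the base. With $\Delta_L$ taken with respect to $G$, define
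\begin{align*}
Ph&=\partial_th-\Delta_Lh-\mathcal L_Zh,\\
Q(h)&=-2\Ric(\bar g)+2\Ric(G)+\mathcal L_W\bar g-\Delta_Lh,\\
S(u)&=8\,du\otimes du-2(\cosh2u-1)(\gamma_1+\gamma_2).
\end{align*}
Both $Q(h)$ and $S(u)$ are even. As usual,
\[
Q(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm(G)*h*h,
\]
with coefficients which depend smoothly on $h$.

\begin{lemma}\label{reduction}
Suppose that for $t\ge0$
\begin{align}
Ph&=Q(h)+S(u),\label{even}\\
u_t&=\Delta_{\bar g}u+(W+Z)u+b^{-2}\sinh2u.\label{odd}
\end{align}
Then both $g=g_u$ and $g=g_{-u}$ solve $\partial_tg=-2\Ric(g)+\mathcal L_{W+Z}g$.
\end{lemma}

\begin{proof}
The system is invariant under $u\mapsto-u$, so it suffices to treat $g=g_u$. Put $l_1=\log b+u$ and $l_2=\log b-u$. On functions on the base we have $\Delta_g=\Delta_{\bar g}$. The Ricci tensor of $g$ is
\[
\Ric(\hat g)-2\sum_i\bigl(\hat\nabla^2l_i+dl_i\otimes dl_i\bigr)+\sum_i\bigl(1-\e^{2l_i}\Delta_gl_i\bigr)\gamma_i .
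\]
Its base part equals that of $\Ric(\bar g)-4\,du\otimes du$. The equations on the spheres are
\[
\partial_tl_i=\Delta_{\bar g}l_i+(W+Z)l_i-\e^{-2l_i}.
\]
Half their difference is \eqref{odd}. Half their sum, together with the base equation, says that $\partial_t\bar g=-2\Ric(\bar g)+\mathcal L_{W+Z}\bar g+S(u)$. Subtracting the equation for $G$ gives \eqref{even}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
We first introduce weights. Choose a smooth function $\Psi_0(s)$ which is constant on each interval $[s_k/8,2s_k]$ and satisfies
\[
\js^2\le\Psi_0\le C_0\js^2,\qquad|\Psi_0^{(i)}|\le C\js^{2-i}\quad(1\le i\le4).
\]
For $T\le T_0/2$ and $-2T\le t\le T$ let
\[
\Psi=(3-\tau-\tau^2)\Psi_0,\qquad\tau=\frac{t+2T}{3T}\in[0,1].
\]
Thus $\Psi_0\le\Psi\le3\Psi_0$, and $\Psi$ is decreasing and concave in $t$. The signal will be bounded by
\[
E=E_0\sin x,\qquad E_0=\Xi\,\bigl(\Phi+\js^{-1}r^{-3}\bigr),\qquad\Xi=\e^{-(3C_0+1-t/T)\js^2}.
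\]
We integrate with respect to $dm=\e^a\,ds\,dx\,d\mu_F$, for which $\partial$ is skew-symmetric. Let $\mathcal H$ be the Hilbert space of even tensors $w$ on $M\times(-2T,T)$ with $\e^\Psi|w|_G\in L^2(dm\,dt)$. We fix $T$ as small as required in Lemmas~\ref{inverse} and~\ref{super} below.

Let $\ell=\ell_0\js^{-2}$, with $\ell_0$ small depending on $T$. By \eqref{phi}, the reference solution has uniformly bounded geometry after parabolic rescaling by $\ell$. For $(p,t)\in M\times[-T,T]$ and $i\in\{0,2\}$, let $[\,\cdot\,]_i(p,t)$ be the rescaled parabolic H\"older norm of order $i+\frac12$ on
\[
B_G(p,\ell)\times\bigl((t-\ell^2,t+\ell^2)\cap[-T,T]\bigr).
\]
On such cylinders, and on those of twice the size, the functions $\ell$, $\e^\Psi$, $E_0$ and $dm/d\mu_G$ vary by bounded factors. We set
\[
\|h\|^2=\int_{-T}^T\int_M\e^{2\Psi}[h]_2^2\,dm\,dt,\qquad\|v\|_E=\sup_{M\times[-T,T]}\frac{[v]_2}{E_0}.
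\]
Each cylinder has measure at least $c\ell^{10}$. Covering it by smaller cylinders and averaging over nearby centres, we find
\begin{equation}\label{pointwise}
[h]_2\le C\ell^{-5}\e^{-\Psi}\|h\| .
\end{equation}

We call $(h,v)$ \emph{admissible} if $h$ is even, $v$ is odd and $\|h\|+\|v\|_E\le\eta_0$, where $\eta_0>0$ is a small constant depending on $T$ and $\ell_0$. To such a pair we associate the $\Gamma$-invariant linear operator
\[
\cM u=\Delta_{\bar g}u+(W+Z)u+b^{-2}\,\frac{\sinh2v}{v}\,u .
\]
We also need its truncations $\cM_j=\cM-\kappa\phi^{-2}\zeta(s/s_j)$. Here $\zeta\ge0$ is smooth, $\zeta=0$ on $(-\infty,2]$ and $\zeta=1$ on $[3,\infty)$. The amplifiers are the compact sets
\[
A_k=\bigl\{|s-s_k|\le1,\ 0\le x\le\pi,\ r\le C_2\log s_k,\ 0\le t\le\min\{\varepsilon_k,T\}\bigr\},
\]
where $C_2\ge1$ is the constant of Lemma~\ref{super}.

The main step is to show that the linear equation for the signal has a small, non-trivial solution with zero initial data.

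\begin{proposition}\label{signal}
There are constants $c_1,C_1>0$ and a compact set $K\subset M\times[0,T]$, contained in $\{0\le x\le\pi\}$, with the following property. For an admissible pair $(h,v)$ let $\Sigma(h,v)$ be the set of odd classical solutions of $u_t=\cM u$ on $M\times[-T,T]$ with
\[
u=0\ \text{ for }t\le0,\qquad0\le u\le E\ \text{ for }0\le x\le\pi,\qquad\int_Ku\,dm\,dt\ge c_1 .
\]
Then $\Sigma(h,v)$ is non-empty and convex, and its elements satisfy $\|u\|_E\le C_1$.
\end{proposition}

\begin{proof}
Convexity is clear, and the last bound follows from Schauder estimates at scale $\ell$. It remains to find an element of $\Sigma(h,v)$.

Fix $j$, and let $0\le\zeta_j\le1$ be a smooth function of $(s,r)$ supported in $\{|s-s_j|\le1,\ r\le2\}$, with $\zeta_j(s_j,1)=1$ and with derivatives bounded independently of $j$. For large $i$ solve $u_t=\cM_ju$ on $\{s^2+r^2<i^2\}\times[0,T]$, with zero boundary values and initial data $\zeta_jE(\cdot,0)$. The solution $u_i$ is odd. In particular it vanishes for $x\in\{0,\pi\}$, so we can apply the maximum principle in $\{0\le x\le\pi\}$.

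By Lemma~\ref{super}, $E$ is a supersolution outside the compact set $A=A_1\cup\dots\cup A_j$. On $A$ we have $(\partial_t-\cM_j)E\ge-C(j)E$. Hence
\[
0\le u_i\le\e^{C(j)t}E,
\]
and $\Lambda_i=\sup_Au_i/E$ lies in $[1,\e^{C(j)T}]$. Here we take the supremum over $0<x<\pi$. A second application of the maximum principle, outside $A$, shows that $u_i\le\Lambda_iE$ throughout $\{0\le x\le\pi\}$.

A subsequence of $u_i/\Lambda_i$ converges locally in $C^{2,1}$ to an odd solution $u^j$ on $M\times[0,T]$. The quotients by $\sin x$ converge locally uniformly as well. Therefore
\[
0\le u^j\le E\quad\text{for }0\le x\le\pi,\qquad\sup_Au^j/E=1,
\]
and $u^j(\cdot,0)$ is a multiple of $\zeta_jE(\cdot,0)$ by a factor at most one. Schauder estimates up to the initial time give $[u^j]_2\le C_1E_0$ for $t\ge0$, with $C_1$ independent of $j$ and of $(h,v)$.

For some $k\le j$ there is a point of $A_k$ with $0<x<\pi$ at which $u^j\ge E/2$. By Lemma~\ref{growth} we have $k\le k_0$, where $k_0$ is independent of $j$ and $(h,v)$. Let
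\[
K=\{|s|\le s_{k_0}+1,\ 0\le x\le\pi,\ r\le C_2\log s_{k_0},\ 0\le t\le T\}.
\]
The functions $u^j/\sin x$ are equicontinuous on $K$. Thus $\int_Ku^j\,dm\,dt\ge c_1$ for a uniform $c_1>0$.

Now let $j\to\infty$. On any given compact set the initial data eventually vanish and $\cM_j=\cM$. A subsequential limit of $u^j$, extended by zero for $t<0$, belongs to $\Sigma(h,v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After multiplying by $\R^{n-8}$ it suffices to treat $n=8$. We take $\sigma=\min\{\delta/3,1/5\}$. For $0<\eta\le\eta_0/(1+C_1)$ let $\mathcal C$ be the set of pairs $(h,v)$ on $M\times[-T,T]$ with $h$ even, $v$ odd, $v=0$ for $t\le0$, and
\[
\|h\|\le\eta,\qquad\|v\|_E\le C_1\eta .
\]
This set is convex. By \eqref{pointwise}, the Arzel\`a--Ascoli theorem and Fatou's lemma it is compact in $C^{2,1}_{\mathrm{loc}}$.

Let $\chi(t)$ be smooth, with $\chi=0$ for $t\le-2T/3$ and $\chi=1$ for $t\ge-T/3$. For $(h,v)\in\mathcal C$ put $w=\chi\,(Q(h)+S(v))$, extended by zero for $t<-T$. By \eqref{pointwise},
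\[
[w]_0\le C\ell^{-2}\bigl([h]_2^2+[v]_2^2\bigr)\le C\eta\,\ell^{-7}\e^{-\Psi}[h]_2+C\eta^2\ell^{-2}E_0^2 .
\]
The function $\ell^{-7}\e^{-\Psi}$ is bounded. Moreover $\e^\Psi\ell^{-2}E_0^2$ is square integrable, since $\Xi\le\e^{-\Psi}$ and $d\mu_F$ is a multiple of $r^4dr$ on radial functions. Hence
\[
\int_{-T}^T\int_M\e^{2\Psi}[w]_0^2\,dm\,dt\le C\eta^4 .
\]
Let $\mathcal G$ be the right inverse of $P$ from Lemma~\ref{inverse}. The interior Schauder estimate bounds $[\mathcal Gw]_2$ by the rescaled H\"older norm of $\ell^2w$ and the $L^2$-average of $\mathcal Gw$ on the doubled cylinder. Squaring and integrating this estimate gives $\|\mathcal Gw\|\le C\eta^2$. We fix $\eta$ so small that $C\eta^2\le\eta$. By Proposition~\ref{signal},
\[
(h,v)\longmapsto\{\mathcal Gw\}\times\eta\,\Sigma(h,v)
\]
assigns to each point of $\mathcal C$ a non-empty convex subset of $\mathcal C$.

This map has closed graph. Indeed, along a convergent sequence in $\mathcal C$ the tensors $w$ converge pointwise and stay bounded in $\mathcal H$. So they converge weakly, and so do the tensors $\mathcal Gw$. The conditions which define $\Sigma(h,v)$ also pass to the limit.

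By the theorem of Fan and Glicksberg \cite{Fan52,Gli52}, every map with closed graph from a non-empty compact convex subset of a locally convex space to its non-empty convex subsets has a fixed point. We obtain a pair $(h,u)$ which solves \eqref{even} and \eqref{odd} for $-T/3\le t\le T$, such that $u=0$ for $t\le0$ and $u\not\equiv0$. By parabolic regularity it is smooth for $-T/3<t\le T$.

By \eqref{pointwise} and the bound on $\|u\|_E$, the tensors $g_{\pm u}-G$ are uniformly small, and their first two covariant derivatives are bounded. Hence the metrics $g_{\pm u}$ are complete and
\[
|\Ric(g_{\pm u})|\le C,\qquad|\Rm(g_{\pm u})|\le C\js^{2+\delta}.
\]
The smooth vector field $W+Z$ is bounded. Therefore $-(W+Z)$ generates diffeomorphisms $\varphi_t$, $0\le t\le T$, with $\varphi_0=\mathrm{id}$. They commute with $\iota$ and move points by a bounded distance. By Lemma~\ref{reduction},
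\[
g^\pm(t)=\varphi_t^*\,g_{\pm u}(t)
\]
are Ricci flows with the same initial metric. They satisfy the required curvature bounds, and $\iota^*g^+=g^-$.

Finally, let $t_0\in[0,T)$ be the largest time up to which $u$ vanishes. By the strong maximum principle, $u>0$ for $0<x<\pi$ and $t>t_0$. Hence $g^+(t)\neq g^-(t)$ for all $t>t_0$. Taking $t_0$ as the new initial time completes the proof.
\end{proof}

\section{Estimation of Linear Operators}\label{linear}
It remains to prove the three lemmas used above. The first one provides the even part of the metric. No initial values are prescribed in it, and this freedom is what suppresses the symmetric instability.

\begin{lemma}\label{inverse}
If $T$ is small enough, there is a bounded linear operator $\mathcal G:\mathcal H\to\mathcal H$ such that $P\mathcal Gw=w$ in the sense of distributions.
\end{lemma}

\begin{proof}
In this proof constants are independent of $T$. Norms, inner products and adjoints refer to $L^2(dm\,dt)$ unless stated otherwise. It suffices to prove
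\begin{equation}\label{dual}
\|\e^{-\Psi}\xi\|_{L^2}\le\|\e^{-\Psi}P^*\xi\|_{L^2}
\end{equation}
for smooth even $\xi$ with compact support in $M\times(-2T,T)$. Indeed, the functional $\e^{-\Psi}P^*\xi\mapsto\langle w,\xi\rangle$ then has norm at most $\|w\|_{\mathcal H}$. We represent it by an element $\tilde w$ of the closure of its domain and put $\mathcal Gw=\e^{-\Psi}\tilde w$. By averaging over $\Gamma$, the equation holds for all test tensors.

\emph{Step 1: Decomposition.} We describe tensors by their components in $G$-orthonormal frames adapted to $\R\times S^1\times F$, and denote the product connection by $D$. The Levi-Civita connection of $G$ is $D+\Theta$, where $\Theta_\partial=0$. For $X$ tangent to $F$ or to $S^1$, the endomorphism $\Theta_X$ is an infinitesimal rotation in the plane of $X$ and $\partial$, with coefficient $\partial f$ or $\partial f-\partial\omega$ respectively. Thus $\Theta$ is bounded and $D$-parallel along $S^1\times F$. The drift $(7\partial f-\partial\omega)\partial$ in the Laplacian cancels against $Z$, and we obtain
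\[
P=\partial_t-\partial^2-\mathcal F-\mathcal B-\mathcal D,\qquad\mathcal F=\phi^{-2}\bigl(\Delta_F+2\mathring R_F+\kappa\e^{2\omega}\partial_x^2\bigr).
\]
Here $\mathcal B=2\sum\Theta_XD_X$, summed over an orthonormal frame of $S^1\times F$, and $\mathcal D$ is a bounded symmetric endomorphism. The operators $\mathcal F$ and $\mathcal B$ are symmetric on each fibre $S^1\times F$. In particular
\[
-P^*=\partial_t+\partial^2+\mathcal F+\mathcal B+\mathcal D+a_t .
\]

Call the components with both indices tangent to $F$ the $F$-block. On a tensor in the $F$-block, $\mathcal B$ is a multiple of the divergence along $F$, placed in the mixed components. On trace-free tensors in the $F$-block, $\mathcal D$ is multiplication by a bounded function of $(s,t)$. By Lemma~\ref{fibre}, therefore,
\begin{equation}\label{mode}
-P^*(\beta e_i)=\bigl(\beta_t+\partial^2\beta+\mu_i\phi^{-2}\beta+O(1)\beta\bigr)e_i
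\end{equation}
for $\beta=\beta(s,t)$. Consequently $P^*$ commutes with the orthogonal projection, in each $L^2(S^1\times F)$, onto the closed span of the $e_i$. Write $\xi=\sum\beta_ie_i+\xi^\perp$ accordingly. Since the $\mu_i$ are bounded, both parts lie in all Sobolev spaces of the fibre. By orthogonality we may prove \eqref{dual} for $\xi^\perp$ and for each $\beta_ie_i$ separately. In both cases we use the identity
\begin{equation}\label{conj}
\e^{-\Psi}(\partial_t+\partial^2)\e^\Psi=\partial^2+\Psi_t+(\partial\Psi)^2+\mathcal A-\tfrac12a_t,
\end{equation}
in which $\mathcal A=\partial_t+\frac12a_t+2(\partial\Psi)\partial+\partial^2\Psi$ is skew-symmetric.

\emph{Step 2: The stable part.} Let $z=\e^{-\Psi}\xi^\perp=z_1+z_2$, where $z_1$ is the $F$-block, and work on one fibre. The $x$-average of $z_1$ is orthogonal to all $e_i$, so its contribution to $\langle\mathcal Fz_1,z_1\rangle$ is non-positive. All other Fourier modes of $z_1$ have frequency at least two, because $z_1$ is $\pi$-periodic. On these modes
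\[
\mathcal F\le\phi^{-2}\bigl(\tfrac{14}5-4\kappa\e^{2\omega}\bigr)\le C .
\]
For the last inequality we used that $4\kappa>14/5$ and $\omega\to0$ as $|s|\to\infty$.

Since $\mathring R_F$ vanishes on $z_2$, we have $\langle\mathcal Fz_2,z_2\rangle=-\|Dz_2\|_{L^2}^2$, the derivative being taken along the fibre. Since $\mathcal B$ is symmetric and $\langle\mathcal Bz_1,z_1\rangle=0$, we also have $|\langle\mathcal Bz,z\rangle|\le C\|Dz_2\|_{L^2}\|z\|_{L^2}$. Altogether,
\[
\langle(\mathcal F+\mathcal B)z,z\rangle\le C\|z\|_{L^2}^2 .
\]
Now $\Psi_t\le-\Psi_0/(3T)$ and $(\partial\Psi)^2\le C\Psi_0$. Integrating in $s$ and $t$ and using \eqref{conj}, we find for small $T$
\[
-\langle\e^{-\Psi}P^*\xi^\perp,z\rangle\le\iint\bigl(\Psi_t+(\partial\Psi)^2+C\bigr)|z|^2\le-\|z\|_{L^2}^2 .
\]
This proves \eqref{dual} for $\xi^\perp$.

\emph{Step 3: The unstable part.} Put $z=\e^{-\Psi}\beta_i$ and
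\[
Y=\mu_i\phi^{-2}+\Psi_t+(\partial\Psi)^2,\qquad\mathcal S=\partial^2+Y,\qquad\nu=a_t+2\partial^2\Psi .
\]
Since $[\partial,\partial_t]=a_t\partial$, we have $[\partial,\mathcal A]=\nu\partial+\frac12\partial\nu$. Integration by parts gives
\begin{align*}
2\langle\mathcal Sz,\mathcal Az\rangle&=\iint-2\nu(\partial z)^2+\bigl(\tfrac12\partial^2\nu-Y_t-2\partial\Psi\,\partial Y\bigr)z^2\\
&=2\langle\mathcal Sz,\nu z\rangle-\iint\bigl(2\nu Y+\tfrac12\partial^2\nu+Y_t+2\partial\Psi\,\partial Y\bigr)z^2 .
\end{align*}
Adding $\|\mathcal Sz\|_{L^2}^2$ and completing the square, we arrive at
\begin{equation}\label{carleman}
\|(\mathcal S+\mathcal A)z\|_{L^2}^2\ge-\iint\bigl(Y_t+\nu^2+2\nu Y+\tfrac12\partial^2\nu+2\partial\Psi\,\partial Y\bigr)z^2 .
\end{equation}

The term $-Y_t$ contains $-\Psi_{tt}=2\Psi_0/(9T^2)$. We claim that all other terms are $O(\Psi_0/T)$. On the support of $\Psi_0'$ we have $\operatorname{dist}(s,J)\ge c\js$. There the derivatives of $a$ decay exponentially, and $\phi^{-2}$ and $\partial\phi^{-2}$ are bounded. It follows that $\nu$ and $\partial^2\nu$ are bounded, and that
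\[
\phi^{-2}\partial^2\Psi=O(1),\qquad\partial\Psi\,\partial\phi^{-2}=O(\js).
\]
The only other terms which contain $\phi^{-2}$ are bounded by
\[
C(|f_t|+|a_t|)\phi^{-2}\le C\js^{-4\sigma}\js^{2+3\sigma}\le C\Psi_0 .
\]
The remaining terms are controlled by $|\Psi_t|\le\Psi_0/T$ and $|\partial\Psi|+T|\partial\Psi_t|\le C\js$. This proves the claim.

For small $T$ the right hand side of \eqref{carleman} is thus at least $\|z\|_{L^2}^2/(9T^2)$, uniformly in $i$. This absorbs the bounded terms of order zero in \eqref{mode} and \eqref{conj}, and \eqref{dual} follows.
\end{proof}

For the other two lemmas we write $\cM=\cM_0+\mathcal R$, where
\[
\cM_0=\partial^2+\phi^{-2}\bigl(\Delta_F+6r^{-2}+\kappa\e^{2\omega}\partial_x^2\bigr)
\]
corresponds to $h=0$ and $v=0$. This operator is symmetric with respect to $dm$, and for $\beta=\beta(s,t)$
\begin{equation}\label{separation}
\cM_0(\beta\,\Phi\sin x)=(\partial^2\beta+\cV\beta)\,\Phi\sin x .
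\end{equation}
If $(h,v)$ is admissible and $\psi=\beta\,\Upsilon\sin x$ with $\Upsilon=\Phi$ or $\Upsilon=r^{-3}$, then
\begin{equation}\label{error}
|\mathcal R\psi|+|\mathcal R^*\psi|\le C\eta_0\bigl(|\beta|+|\beta_s|+|\beta_{ss}|\bigr)\Upsilon\,|\sin x| .
\end{equation}
Indeed, by \eqref{pointwise} the coefficients of order $i$ of $\mathcal R$ and $\mathcal R^*$ are $O(\eta_0\js^{-N})$ in $C^i$, for every $N$. This bounds the terms of order zero. The terms of positive order vanish at $x\in\{0,\pi\}$ by reflection symmetry. Their $x$-derivative obeys \eqref{error} without the factor $|\sin x|$, which gives the claim.

\begin{lemma}\label{super}
If first $T$ and then $\eta_0$ are small enough, there is $C_2\geq1$ such that for all admissible pairs and all $j$
\[
(\partial_t-\cM_j)E\ge0\quad\text{on }\{0\le x\le\pi,\ 0\le t\le T\}\setminus(A_1\cup\dots\cup A_j).
\]
\end{lemma}

\begin{proof}
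We have $\Xi_t=\js^2\Xi/T$. The first two $s$-derivatives of $\Xi$ and of $\js^{-1}\Xi$ are at most $C\js^2$ times these functions, with $C$ independent of $T$. Moreover
\[
(\Delta_F+6r^{-2})r^{-3}=6r^{-5}-9r^{-8}.
\]
Since $\omega$ is bounded and $\Phi$ is positive, this gives
\[
\bigl(\kappa\e^{2\omega}-\Delta_F-6r^{-2}\bigr)r^{-3}\ge cr^{-3}-C\Phi .
\]
By \eqref{phi} we have $\js^{-1}\phi^{-2}\le C\js^2$. Using \eqref{separation} and \eqref{error}, we obtain for small $T$ and $\eta_0$
\[
(\partial_t-\cM_j)E\ge\frac{\js^2}{2T}E+\Xi\sin x\,\Bigl(c\js^{-1}\phi^{-2}r^{-3}+\bigl(\kappa\phi^{-2}\zeta(s/s_j)-\cV\bigr)\Phi\Bigr).
\]
By Lemma~\ref{potential}(ii), the right hand side is non-negative for small $T$, except possibly where $|s-s_k|\le1$ and $t\le\varepsilon_k$ for some $k$. There we use $\cV\le\kappa\phi^{-2}$. If $k>j$, then $\zeta(s/s_j)=1$ and we are done. If $k\le j$, it suffices that $\kappa\Phi\le c\js^{-1}r^{-3}$. By the exponential decay of $\Phi$, this holds for $r\ge C_2\log s_k$ with a suitable $C_2$.
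\end{proof}

The last lemma shows that a solution below $E$ stays well below $E$ in all distant amplifiers. Otherwise the next amplifier would lift it above $E$.

\begin{lemma}\label{growth}
If $\eta_0$ is small enough, there is $k_0$, independent of $j$ and of the admissible pair, with the following property. Let $u$ be an odd solution of $u_t=\cM_ju$ on $M\times[0,T]$ with $[u]_2\le C_1E_0$, and with $0\le u\le E$ for $0\le x\le\pi$. Then $u<E/2$ on $A_k\cap\{0<x<\pi\}$ whenever $k_0<k\le j$.
\end{lemma}

\begin{proof}
Suppose that $u\ge E/2$ at such a point, with coordinates $s_*$ and $t_*$. Put $\varepsilon=\varepsilon_{k-1}$, and assume that $k\geq2$ is so large that $\varepsilon\le T$. Since $t_*\le\varepsilon/100$, we have $t_*+\varepsilon^3\le\varepsilon/12$.

Let $z(t)$ move linearly from $s_*$ to $s_{k-1}$ during $[t_*,t_*+\varepsilon^3]$, and stay at $s_{k-1}$ until $t=\varepsilon/6$. Define
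\[
q=\Bigl(1-\frac{4(s-z(t))^2}{\varepsilon}\Bigr)_+,\qquad\psi=q^4\,\Phi\sin x,\qquad I(t)=\int_Mu\psi\,dm .
\]
Note that $u\psi\ge0$ on $M$, and that $I\le C$ because $|u|\le|E|$.

We first bound $I(t_*)$ from below. The bound on $[u]_2$ shows that near the given point the spatial gradient of $u/\sin x$ is at most $Cs_k^NE_0$, for some fixed $N$. Hence $u/\sin x\ge E_0/4$ on a ball around this point whose radius is a fixed negative power of $s_k$. On this ball $r\le C\log s_k$, so $\Phi\ge s_k^{-C}$. It follows that
\begin{equation}\label{start}
I(t_*)\ge\e^{-Cs_k^2}.
\end{equation}

On the support of $\psi$ we have $\cM_j=\cM$. The function $\beta=q^4$ satisfies
\[
\beta_{ss}\ge\frac{cq^2-Cq^4}{\varepsilon},\qquad|\beta_{ss}|\le\frac{Cq^2}{\varepsilon},\qquad|\beta_s|\le\frac{Cq^3}{\sqrt\varepsilon},\qquad\beta_t=-z'\beta_s .
\]
For small $\eta_0$, the positive term $cq^2/\varepsilon$ absorbs the second order term in \eqref{error}. By Young's inequality it also absorbs the first order terms, at the cost of $C(\varepsilon^{-1}+z'^2)q^4$. With \eqref{separation} we conclude that
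\[
\psi_t+\cM^*\psi+a_t\psi\ge\bigl(\cV-C\varepsilon^{-1}-Cz'^2\bigr)\psi\quad\text{for }0\le x\le\pi .
\]
Both sides are odd. We multiply by $u$ and integrate over $M$. Integration by parts is justified by the decay of $\Phi$, and yields
\[
I'\ge\Bigl(\inf_{\operatorname{supp}\psi(\cdot,t)}\cV-C\varepsilon^{-1}-Cz'^2\Bigr)I .
\]

While $z$ moves, we have $|z'|\le2s_k\varepsilon^{-3}$ and $\cV\ge-Cs_k^{2+\sigma}$ by Lemma~\ref{potential}(i). Afterwards $z$ rests for a time at least $\varepsilon/12$. During this time $\cV\ge c\,s_k^{2+\sigma}\varepsilon$ on the support of $\psi$, by Lemma~\ref{potential}(iii) and since $s_{k-1}/s_k$ is constant. Together with \eqref{start} this gives
\[
\log I(\varepsilon/6)\ge c\,s_k^{2+\sigma}\varepsilon^2-Cs_k^{2+\sigma}\varepsilon^3-Cs_k^2\varepsilon^{-3}-Cs_k^2 .
\]
Now $\varepsilon=100s_k^{-\sigma/10}$. The first term on the right has order $s_k^{2+8\sigma/10}$, and the others have order at most $s_k^{2+7\sigma/10}$. As $I\le C$, this bounds $k$.
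\end{proof}

\appendix
\section{Appendix}

\subsection{Spectral Results}\label{spectral}
We prove Lemma~\ref{fibre}. On functions of $r$ we have $\Delta_F=U\partial_r^2+(4r^{-1}-r^{-4})\partial_r$, and the volume element is a multiple of $r^4dr$. The potentials of both operators tend to zero at infinity, so their essential spectra lie in $(-\infty,0]$.

(i) Let $\kappa$ be the top of the spectrum of $\Delta_F+6r^{-2}$ on functions of $r$. The integrals $m_i=\int_1^\infty r^i\e^{-3(r-1)}dr$ satisfy $m_1=\frac49$, $m_2=\frac{17}{27}$ and $m_4=\frac{131}{81}$. The test function $\e^{-3r/2}$ therefore gives
\[
\kappa\ge\frac{6m_2-\frac94(m_4-m_1)}{m_4}=\frac{369}{524}>\frac7{10}.
\]
Hence $\kappa$ is an eigenvalue with a positive eigenfunction $\Phi$. Comparison with $\e^{-r/2}$ for large $r$ shows that $\Phi$ decays exponentially. Since $F$ has bounded geometry, the Harnack and Schauder estimates give $|\nabla^i\Phi|\le C_i\Phi$. The case $i=1$ implies the lower bound.

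(ii) The positive spectrum consists of eigenvalues. Let $e$ be an invariant eigentensor with eigenvalue $\mu>0$. On a Ricci-flat manifold, trace and divergence intertwine $\Delta_L$ with the rough Laplacians on functions and one-forms. These are non-positive in $L^2$, so $e$ is trace-free and divergence-free.

By invariance $e$ is diagonal. We write its eigenvalues in the directions of $\theta$, of $r$ and of the four spherical directions as
\[
2y+\tfrac z2,\qquad2y-\tfrac z2,\qquad-y,
\]
so that $2|e|^2=24y^2+z^2$. The sectional curvature of the $(\theta,r)$-plane is $6r^{-5}$, and that of the mixed planes is $-\frac32r^{-5}$. For a spherical direction, the sectional curvatures with the three other spherical directions add up to $3r^{-5}$. With $X=U/r^2$ we find
\begin{align*}
2|\nabla e|^2&=U(24y'^2+z'^2)+\frac{U'^2}{U}z^2+4X(6y-z)^2,\\
4\langle\mathring R_Fe,e\rangle&=r^{-5}(432y^2-12z^2).
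\end{align*}
The maximum of $12X-12r^{-5}=12r^{-2}-24r^{-5}$ is $\frac{36}5\,5^{-2/3}<\frac{14}5$. Therefore
\[
48Xyz-\bigl(4X+12r^{-5}+\tfrac{14}5\bigr)z^2\le48Xyz-16Xz^2\le36Xy^2 .
\]
Discarding the terms with $z'^2$ and $U'^2$, we obtain
\begin{equation}\label{form}
\bigl(\mu-\tfrac{14}5\bigr)\int_F|e|^2\le12\int_F-|\nabla y|^2+\bigl(18r^{-5}-\tfrac92X-\tfrac{14}5\bigr)y^2 .
\end{equation}

The positive function $y_0=r^{-13/3}\e^{-3r/4}$ satisfies $(\Delta_F+18r^{-5}-\frac92X)y_0=Hy_0$, where
\[
H=\frac9{16}+\frac7{2r}+\frac{23}{18r^2}-\frac9{16r^3}-\frac{23}{4r^4}+\frac{67}{18r^5}.
\]
In terms of $d=1-r^{-1}\in[0,1]$ this reads
\[
H=\frac{11}4+\frac d{48}+d^2p(d),\qquad p(d)=\frac{37}{16}-\frac{1967}{144}d+\frac{463}{36}d^2-\frac{67}{18}d^3 .
\]
The polynomial $p$ is convex on $[0,1]$ and negative at $\frac14$ and at $1$, hence negative on $[\frac14,1]$. On $[0,\frac14]$ we have $d^2p(d)\le d^2(\frac{37}{16}-10d)<\frac1{50}$. Thus
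\[
H<\frac{11}4+\frac1{48}+\frac1{50}<\frac{14}5 .
\]
For compactly supported $y$, the right hand side of \eqref{form} equals
\[
12\int_F-y_0^2|\nabla(y/y_0)|^2+\bigl(H-\tfrac{14}5\bigr)y^2\le0 .
\]
By density it is non-positive for all $y\in H^1(F)$. Hence $\mu\le14/5$.\qed

\subsection{Existence of the Reference Solution}\label{existence}
We prove Lemma~\ref{background}. Since $4\sigma<1$, all derivatives of $f_0$ of positive order are $O(\rho^2)$. The function $\omega_0$ and all its derivatives are $O(\rho)$.

Consider \eqref{G} at $t=0$, with $F$ replaced by flat $\R^6$ and $S^1$ by $\R$. This metric is complete, and its curvature tensor is bounded together with all covariant derivatives. By Shi's existence theorem and derivative estimates \cite{Shi89}, it is the initial value of a complete Ricci flow which has such bounds on some interval $[0,T_0]$. Complete flows of bounded curvature are unique \cite{CZ06}, so this flow is invariant under the Euclidean motions of the two flat factors. It therefore retains the form \eqref{G}.

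The functions $a_t$, $f_t$ and $f_t-\omega_t$ are, up to sign, the eigenvalues of the Ricci tensor. Hence $a$, $f-f_0$ and $\omega$ are bounded with all derivatives, and so is $Z$. Pulling back by the flow of $Z$ gives a solution of \eqref{system} with the same bounds.

Now $\omega$ and $p=\partial f$ are bounded solutions of the linear equations
\[
\omega_t=\partial^2\omega,\qquad p_t=\partial^2p-a_tp,
\]
whose coefficients are bounded with all derivatives. Since $\log\rho$ is Lipschitz, $\rho$ is comparable to a smooth function $\tilde\rho$ with $|\tilde\rho'|+|\tilde\rho''|\le C\tilde\rho$. Comparison with multiples of $\e^{Ct}\tilde\rho$ and $\e^{Ct}\tilde\rho^2$ gives $\omega=O(\rho)$ and $p=O(\rho^2)$. Schauder estimates give the same bounds for all derivatives. By \eqref{system}, the functions $f_t$ and $a_t$ and their derivatives are then $O(\rho^2)$, and we integrate in time.

Finally we apply Seeley's extension operator \cite{See64} in the variable $t$ to $a$, $f-f_0$ and $\omega$. It is linear, commutes with $\partial_s$ and is bounded in every $C^i$-norm, so it preserves all these estimates.\qed

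\begin{thebibliography}{99}
\bibitem{AK22} S.~Angenent and D.~Knopf. \emph{Ricci solitons, conical singularities, and nonuniqueness}. Geom. Funct. Anal. 32 (2022).
\bibitem{CZ06} B.-L.~Chen and X.-P.~Zhu. \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}. J. Differential Geom. 74 (2006).
\bibitem{DeT83} D.~DeTurck. \emph{Deforming metrics in the direction of their Ricci tensors}. J. Differential Geom. 18 (1983).
\bibitem{Fan52} K.~Fan. \emph{Fixed-point and minimax theorems in locally convex topological linear spaces}. Proc. Nat. Acad. Sci. USA 38 (1952).
\bibitem{GH02} G.~Gibbons and S.~Hartnoll. \emph{Gravitational instability in higher dimensions}. Phys. Rev. D 66 (2002).
\bibitem{Gli52} I.~Glicksberg. \emph{A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points}. Proc. Amer. Math. Soc. 3 (1952).
\bibitem{GL93} R.~Gregory and R.~Laflamme. \emph{Black strings and $p$-branes are unstable}. Phys. Rev. Lett. 70 (1993).
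\bibitem{GPY82} D.~Gross, M.~Perry and L.~Yaffe. \emph{Instability of flat space at finite temperature}. Phys. Rev. D 25 (1982).
\bibitem{HW06} M.~Headrick and T.~Wiseman. \emph{Ricci flow and black holes}. Classical Quantum Gravity 23 (2006).
\bibitem{Hor63} L.~H\"ormander. \emph{Linear Partial Differential Operators}. Springer, 1963.
\bibitem{HP26} S.~Huang and Z.~Peng. \emph{Pseudolocality and strong uniqueness for complete Ricci flows}. arXiv:2610.18364.
\bibitem{Kot14} B.~Kotschwar. \emph{An energy approach to the problem of uniqueness for the Ricci flow}. Comm. Anal. Geom. 22 (2014); arXiv:1206.3225.
\bibitem{Kot17} B.~Kotschwar. \emph{Short-time persistence of bounded curvature under the Ricci flow}. Math. Res. Lett. 24 (2017).
\bibitem{KMW16} B.~Kotschwar, O.~Munteanu and J.~Wang. \emph{A local curvature estimate for the Ricci flow}. J. Funct. Anal. 271 (2016).
\bibitem{Lee25} M.-C.~Lee. \emph{Uniqueness of Ricci flow with scaling invariant estimates}. arXiv:2503.20292.
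\bibitem{See64} R.~Seeley. \emph{Extension of $C^\infty$ functions defined in a half space}. Proc. Amer. Math. Soc. 15 (1964).
\bibitem{Shi89} W.-X.~Shi. \emph{Deforming the metric on complete Riemannian manifolds}. J. Differential Geom. 30 (1989).
\bibitem{Top12} P.~Topping. \emph{Uniqueness and nonuniqueness for Ricci flow on surfaces: reverse cusp singularities}. Int. Math. Res. Not. (2012).
\bibitem{Top15} P.~Topping. \emph{Uniqueness of instantaneously complete Ricci flows}. Geom. Topol. 19 (2015).
\bibitem{Tyc35} A.~Tychonoff. \emph{Th\'eor\`emes d'unicit\'e pour l'\'equation de la chaleur}. Mat. Sb. 42 (1935).
\end{thebibliography}

\end{document}
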